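\documentclass[11pt, reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\ten}{\,\overline{\otimes}\,}
\newcommand{\on}{\curvearrowright}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Tr}{\mathrm{Tr}}

\theoremstyle{plain}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newtheorem{mycor}[mytheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

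\title[Tensor Decompositions and Proper Proximality]{Tensor Decompositions of Von Neumann Algebras of Weakly Amenable Properly Proximal Groups and Their Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the tensor product decompositions of the group and group measure space ${\rm II}_1$ factors of an arbitrary weakly amenable, properly proximal group $\Gamma$. If $\Gamma$ is icc, every decomposition of $L(\Gamma)$ comes from a direct product decomposition of $\Gamma$. If $\R$ is the orbit relation of any free ergodic probability measure preserving action of $\Gamma$, every decomposition of $L(\R)$ comes from a direct product decomposition of $\R$, twisted by a scalar 1-cocycle. No rank one structure is assumed. For groups, the proof builds a completely bounded projection onto a tensor factor and converts it into an invariant mean on the small-at-infinity boundary. Product rigidity and unique prime factorization for group factors follow for the whole class. We finish by removing strong ergodicity from Hoff's unique prime factorization theorem: in his setting, scalar 1-cocycles account for all of the non-uniqueness caused by property Gamma.
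\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of results}
A direct product decomposition of a countable group $\Gamma$, or of a countable probability measure preserving (pmp) equivalence relation $\R$, gives a tensor product decomposition of $L(\Gamma)$ or $L(\R)$. A basic problem about ${\rm II}_1$ factors is to decide when there are no others. Its first case is to decide when these factors are \emph{prime}, that is, not tensor products of two ${\rm II}_1$ factors.

Primeness was proved by Ge for the free group factors \cite{Ge98}, by Ozawa for hyperbolic groups \cite{Oz04}, and by Peterson for groups with positive first $\ell^2$-Betti number \cite{Pe09}. Ozawa and Popa obtained the first unique prime factorization theorem \cite{OP04}. Hoff \cite{Ho16} proved primeness of $L(\R)$ when $\R$ is ergodic, nonamenable, and has an unbounded 1-cocycle into a mixing representation weakly contained in the regular representation. He also proved unique factorization for products of such relations when they are strongly ergodic.

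Other results recover a product structure from a tensor decomposition. Chifan, de Santiago and Sinclair did so for groups whose von Neumann algebra is that of a product of hyperbolic groups \cite{CdSS16}. Drimbe, Hoff and Ioana did so for groups measure equivalent to such a product \cite{DHI19}, and Drimbe for actions of products of hyperbolic groups with property (T) \cite{Dr20}. In all of these results the group comes with rank one pieces, and the proof locates the tensor factors relative to those pieces. A different approach, due to Isono and Marrakchi \cite{IM22}, handles compact actions of higher rank lattices.

Here we solve the problem under two analytic hypotheses, without assuming that any such pieces exist. Let $\W$ be the class of infinite countable groups that are weakly amenable \cite{CH89} and properly proximal \cite{BIP21}; the definitions are recalled in Section \ref{SS: W}. This class contains the non-elementary hyperbolic groups, the lattices in products of noncompact rank one simple Lie groups with finite center, and the CAT(0) cubical groups that are non-elementary in the sense of \cite{HHL23} (see also \cite{GH10, Oz08}). It is closed under finite direct products, measure equivalence, and isomorphism of group von Neumann algebras \cite{BIP21, CH89, IPR24, Oz12}.

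\begin{mytheorem}\label{T: group}
Let $\Gamma \in \W$ be icc, and suppose $L(\Gamma) = P \ten Q$ for ${\rm II}_1$ factors $P$ and $Q$. Then there are a decomposition $\Gamma = \Gamma_1 \times \Gamma_2$, a number $t > 0$ and a unitary $u \in L(\Gamma)$ such that
\[ P^t = uL(\Gamma_1)u^* \quad\text{and}\quad Q^{1/t} = uL(\Gamma_2)u^*. \]
In particular, $L(\Gamma)$ is prime if and only if $\Gamma$ is not a direct product of two nontrivial groups.
\end{mytheorem}

As usual, $P \ten Q$ is identified with $P^t \ten Q^{1/t}$. Theorem \ref{T: group} extends the product rigidity theorem of \cite{CdSS16} and the factorization theorem of \cite{OP04} from hyperbolic groups to all of $\W$:

\begin{mycor}\label{C: product}
Let $\Gamma_1, \dots, \Gamma_k \in \W$ be icc and set $M = L(\Gamma_1) \ten \cdots \ten L(\Gamma_k)$.

(1). If $M = L(\Lambda)$ for a countable group $\Lambda$, then $\Lambda = \Lambda_1 \times \cdots \times \Lambda_k$, and up to unitary conjugacy $L(\Lambda_i) = L(\Gamma_i)^{t_i}$ for some $t_i > 0$ with $t_1 \cdots t_k = 1$.

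(2). Suppose no $\Gamma_i$ is a nontrivial direct product. Then each $L(\Gamma_i)$ is prime. If $M = P_1 \ten \cdots \ten P_m$ with each $P_j$ a prime ${\rm II}_1$ factor, then $m = k$, and up to reordering, amplification and unitary conjugacy $P_i = L(\Gamma_i)$.
\end{mycor}

For equivalence relations the statement needs one adjustment. Each 1-cocycle $c \in Z^1(\R, S^1)$ defines an automorphism $\psi_c$ of $L(\R)$, which can move a tensor decomposition. We call a decomposition $L(\R) = P \ten Q$ \emph{classical} if there are a product decomposition $\R = \cS_1 \times \cS_2$, a cocycle $c \in Z^1(\R, S^1)$ and a unitary $u \in L(\R)$ with
\[ P = u\psi_c(L(\cS_1))u^* \quad\text{and}\quad Q = u\psi_c(L(\cS_2))u^*. \]

\begin{mytheorem}\label{T: action}
Let $\R$ be the orbit relation of a free ergodic pmp action $\Gamma \on X$ of an infinite group. Assume that $\Gamma \in \W$, or that $\Gamma$ is properly proximal and the action is compact. Then every decomposition of $L(\R)$ as a tensor product of two ${\rm II}_1$ factors is classical. In particular, $L(\R)$ is prime if and only if $\R$ is not a product of two equivalence relations with infinite classes.
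\end{mytheorem}

When $\Gamma \in \W$ there is no assumption on the action, so $L(\R)$ may have property Gamma. We deduce Theorem \ref{T: action} from a general principle, Theorem \ref{T: flip}: for any ergodic $\R$, uniqueness of the Cartan subalgebra of $L(\R \times \R)$ forces every tensor decomposition of $L(\R)$ to be classical.

Finally, we return to the setting of \cite{Ho16}. Hoff showed that factorization fails to be unique up to unitary conjugacy as soon as two of the factors have property Gamma \cite[Theorem B]{Ho16}. For this reason he assumed strong ergodicity, and he left open even the case of a single factor with property Gamma. The following theorem allows any number of them and identifies the obstruction.

\begin{mytheorem}\label{T: gamma}
For $1 \le i \le k$, let $\R_i$ be an ergodic nonamenable countable pmp equivalence relation with an unbounded 1-cocycle into a mixing orthogonal representation weakly contained in the regular representation. Set $\R = \R_1 \times \cdots \times \R_k$, and $M_I = \overline{\bigotimes}_{i \in I} L(\R_i)$ for $I \subset \{1, \dots, k\}$.

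(1). If $L(\R) = P \ten Q$ for ${\rm II}_1$ factors $P$ and $Q$, then there are a set $I$, a number $t > 0$, a cocycle $c \in Z^1(\R, S^1)$ and a unitary $u$ such that $P^t = u\psi_c(M_I)u^*$ and $Q^{1/t} = u\psi_c(M_{I^c})u^*$.

(2). If $L(\R) = P_1 \ten \cdots \ten P_m$ with each $P_j$ a prime ${\rm II}_1$ factor, then $m = k$, and after reordering $P_i$ is stably isomorphic to $L(\R_i)$.
\end{mytheorem}

Drimbe proved uniqueness up to stable isomorphism, without strong ergodicity, for free actions of icc weakly amenable bi-exact groups, free products and certain wreath products \cite{Dr20}.

Weak amenability is essential to our proof of Theorem \ref{T: group}. The results here therefore say nothing about the group factors of higher rank lattices or about their non-compact actions.

\subsection{Organization and strategy}
Section \ref{S: prelim} collects preliminaries. Section \ref{S: comult} contains the main argument. Write $L(\Gamma) = P \ten Q$, and suppose the Fourier coefficients of some unitaries $v_n \in P$ live on group elements that escape to infinity in the $Q$-direction. If the decomposition came from the group, we could use the commutation of $v_n$ with $Q$ to produce an invariant mean on the boundary of $\Gamma$. In general the natural functional is defined only on finite Fourier series, while the boundary operators we must evaluate have infinite ones. Weak amenability extends the functional but destroys its positivity and its invariance. A theorem of Pisier restores both. The use of completely bounded multipliers to produce central states goes back to Ozawa and Popa \cite{OP10, Oz12}, and our boundary is a variant of the one in \cite{DKEP23}.

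Section \ref{S: group} turns the outcome into subgroups, using results of \cite{Io12, DHI19} and a spectral gap argument, and proves Theorem \ref{T: group} and Corollary \ref{C: product}. Section \ref{S: cartan} gives a criterion for a Cartan subalgebra to split along a tensor decomposition. Combined with the flip automorphisms of \cite{IM22}, it proves Theorem \ref{T: action}. Section \ref{S: gamma} combines the same criterion with Hoff's deformation to prove Theorem \ref{T: gamma}.

\section{Preliminaries}\label{S: prelim}

The letters $M, N, P, Q$ denote separable tracial von Neumann algebras, and we regard $M$ as a subset of $L^2(M)$. We write $(M)_1$ for the unit ball, $\U(M)$ for the unitary group, and $J$ for the canonical conjugation. For $N \subset M$, we write $E_N$, $e_N$ and $\N_M(N)$ for the conditional expectation, the Jones projection and the normalizer. The canonical unitaries of $L(\Gamma)$ are $u_g$. On $L^2(L(\Gamma)) = \ell^2(\Gamma)$ we set $\lambda_g x = u_g x$ and $\rho_g x = xu_g^*$.

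\subsection{Intertwining}

\begin{theorem}[\cite{Po06b}]\label{T: twine}
Let $C \subset eMe$ and $N \subset M$ be von Neumann subalgebras, and let $\mathcal G \subset \U(C)$ be a group generating $C$. The following are equivalent.

(1). No sequence $w_n \in \mathcal G$ satisfies $\|E_N(xw_ny)\|_2 \to 0$ for all $x, y \in M$.

(2). Some nonzero vector of $eL^2(\langle M, e_N\rangle)e$ commutes with $C$.

(3). There are projections $p \in C$ and $f \in N$, a unital normal $*$-homomorphism $\theta: pCp \to fNf$ and a nonzero partial isometry $w \in fMp$ with $\theta(x)w = wx$ for all $x \in pCp$.
\end{theorem}

In this case we write $C \prec_M N$, or simply $C \prec N$. We write $C \prec^s N$ if $Cz \prec N$ for every nonzero projection $z \in C' \cap eMe$. For relative amenability we refer to \cite{OP10}. We use the following facts, from \cite[Lemmas 2.4 and 2.6]{DHI19}, \cite[Lemma 3.5]{Va08} and \cite[Proposition 2.7]{PV14}.

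\begin{lemma}\label{L: facts}
(1). If $C \prec N$, then $Cz \prec^s N$ for some nonzero projection $z \in C' \cap eMe$. If also $e = 1$ and $\N_M(C)' \cap M = \CC$, then $C \prec^s N$.

(2). If $e = 1$ and $C \prec N$, then $N' \cap M \prec C' \cap M$.

(3). If $C \prec^s N$, then $C$ is amenable relative to $N$.

(4). Let $N_1, N_2 \subset M$ form a commuting square with $N_1$ regular. If $C$ is amenable relative to both, then it is amenable relative to $N_1 \cap N_2$.
\end{lemma}

Let $M = P \ten Q$. Call a norm bounded set $S \subset M$ \emph{tight over $P$} if $\sup_{x \in S}\|(1 \otimes (1-f))x\|_2 \to 0$ as $f$ increases to $1$ through finite rank projections on $L^2(Q)$. Tightness is preserved by multiplication on either side by a fixed element of $M$. By \cite[Lemma 2.5]{Va13}, $C \prec^s P$ if and only if $(C)_1$ is tight over $P$.

\begin{lemma}\label{L: local}
Let $M = P \ten Q$ and $N = P_0 \ten Q_0$, where $P_0 \subset P$ and $Q_0 \subset Q$. If $C \subset eNe$ and $C \prec_M P$, then $C \prec_N P_0$.
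\end{lemma}
\begin{proof}
For $x \in N$, $a, a' \in P$ and $b, b' \in Q$ we have $E_P(abxa'b') = aE_{P_0}(xE_{Q_0}(b'b))a'$. So a sequence of unitaries witnessing $C \nprec_N P_0$ also witnesses $C \nprec_M P$.
\end{proof}

\subsection{Weak Amenability and Proper Proximality}\label{SS: W}
A group $\Gamma$ is \emph{weakly amenable} if there are finitely supported functions $m_j: \Gamma \to \CC$ tending pointwise to $1$ whose multipliers $u_g \mapsto m_j(g)u_g$ have completely bounded norm at most a constant $\kappa$. The multipliers $\sum x_gu_g \mapsto \sum m_j(g)x_gu_g$ then satisfy the same bound on every reduced crossed product by $\Gamma$. We denote them by $m_j$ as well.

Let
\[ \bS(\Gamma) = \{F \in \ell^\infty(\Gamma) : F(\,\cdot\, h) - F \in c_0(\Gamma) \text{ for all } h \in \Gamma\}. \]
An infinite group $\Gamma$ is \emph{properly proximal} if $\bS(\Gamma)$ has no state invariant under left translation. This is equivalent to the definition in \cite{BIP21}, by \cite{DKEP23}. Such a group is not inner amenable \cite{BIP21}, so if it is icc then $L(\Gamma)$ does not have property Gamma \cite{Ef75}.

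Infinite direct factors of groups in $\W$ are again in $\W$. Indeed, weak amenability passes to subgroups. An invariant state $\varphi$ on $\bS(\Gamma_1)$ vanishes on $c_0(\Gamma_1)$, so $F \mapsto \varphi(F(\,\cdot\,, e))$ is an invariant state on $\bS(\Gamma_1 \times \Gamma_2)$.

We need the following theorem; see also \cite{CS95}.

\begin{theorem}[Pisier \cite{Pi95}]\label{T: pisier}
Let $Q \subset \cM$ be von Neumann algebras with $Q$ semifinite. If there is a completely bounded projection of $\cM$ onto $Q$, then there is a conditional expectation of $\cM$ onto $Q$, not necessarily normal.
\end{theorem}

\subsection{Equivalence Relations and Cartan Subalgebras}
For an ergodic countable pmp equivalence relation $\R$ on a nonatomic space $X$, the algebra $L(\R)$ is a ${\rm II}_1$ factor with Cartan subalgebra $A = L^\infty(X)$. Its automorphisms fixing $A$ pointwise are exactly the maps $\psi_c$, $c \in Z^1(\R, S^1)$ \cite{FM77}. We use four standard facts.
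\begin{itemize}
\item A Cartan subalgebra of a corner of a ${\rm II}_1$ factor is a corner of a Cartan subalgebra of that factor.
\item Cartan subalgebras $A, B$ of a ${\rm II}_1$ factor with $A \prec B$ are unitarily conjugate \cite[Theorem A.1]{Po06a}.
\item A Cartan subalgebra is Cartan in every intermediate von Neumann algebra \cite{Dy63}.
\item In a finite von Neumann algebra, every projection is equivalent to one in any given maximal abelian subalgebra \cite{Ka84}.
\end{itemize}

\begin{lemma}\label{L: classical}
Let $M = L(\R) = P \ten Q$. If $A$ is unitarily conjugate to $A_P \ten A_Q$ for Cartan subalgebras $A_P \subset P$ and $A_Q \subset Q$, then the decomposition is classical.
\end{lemma}
\begin{proof}
We may assume $A = A_P \ten A_Q$. Then $\R = \cS_1 \times \cS_2$, where $\cS_1$ and $\cS_2$ are the relations of $A_P \subset P$ and $A_Q \subset Q$. The algebra $A_Q' \cap M$ equals both $P \ten A_Q$ and $L(\cS_1) \ten A_Q$. Disintegrating over $A_Q$ gives an isomorphism $L(\cS_1) \to P$ that is the identity on $A_P$. Likewise there is an isomorphism $L(\cS_2) \to Q$ that is the identity on $A_Q$. Their tensor product is an automorphism of $M$ fixing $A$ pointwise, so it is some $\psi_c$.
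\end{proof}

\section{Locating the Comultiplication of a Tensor Factor}\label{S: comult}

In this section $\Gamma \in \W$ is icc and $M = L(\Gamma) = P \ten Q$. Let $\Delta: M \to M \ten M$ be the comultiplication $\Delta(u_g) = u_g \otimes u_g$, as in \cite{IPV13}.

\begin{theorem}\label{T: comult}
We have $\Delta(P) \prec^s_{M \ten M} M \ten P$.
\end{theorem}

\subsection{A boundary adapted to the decomposition}
Define an embedding $\iota: M \to P \ten M$ by $\iota(ab) = a \otimes b$ for $a \in P$ and $b \in Q$. Say that a norm bounded sequence $(x_n)$ in $P \ten M$ \emph{escapes} if $\|(1 \otimes K)x_n\|_2 \to 0$ for every compact operator $K$ on $L^2(M)$. Multiplying an escaping sequence on either side by a fixed element of $P \ten M$ gives an escaping sequence. This is clear for elementary tensors and follows in general by $\|\cdot\|_2$-approximation.

Let $\X$ be the set of $T \in \B(L^2(M))$ such that
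\begin{equation}\label{E: boundary}
\langle (1 \otimes T)(x_nz), y_n\rangle - \langle (1 \otimes T)x_n, y_nz^*\rangle \to 0
\end{equation}
for all escaping sequences $(x_n), (y_n)$ and all $z \in P \ten M$. We let $\ell^\infty(\Gamma)$ act on $L^2(M) = \ell^2(\Gamma)$ by multiplication.

\begin{lemma}\label{L: system}
$\X$ is a self-adjoint subspace containing $\bS(\Gamma)$, and $M\X M \subset \X$.
\end{lemma}
\begin{proof}
Self-adjointness is clear. The bimodule property holds because left multiplication by $1 \otimes M$ preserves escaping sequences and commutes with right multiplication.

Let $F \in \bS(\Gamma)$. The left side of \eqref{E: boundary} is bounded by a constant times $\|z\|_2$, uniformly in $n$, so it suffices to treat $z = a \otimes u_h$. Right multiplication by $a \otimes 1$ commutes with $1 \otimes F$, and $[F, \rho_h^*]$ is compact. This gives \eqref{E: boundary}.
\end{proof}

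For $T \in \B(L^2(M))$, define $\tilde T \in \B(L^2(M))$ by
\[ \langle \tilde Tx, y\rangle = \langle (1 \otimes T)\iota(x), \iota(y)\rangle, \qquad x, y \in M. \]
The map $T \mapsto \tilde T$ is unital, completely positive and $Q$-bimodular, and $\tilde x = E_Q(x)$ for $x \in M$.

For any $T \in \B(\ell^2(\Gamma))$ and $h \in \Gamma$, let $T_h \in \ell^\infty(\Gamma)$ be the function
\[ T_h(g) = \langle Tu_{h^{-1}g}, u_g\rangle, \]
so that formally $T = \sum_h T_h\lambda_h$. Let $\mathcal I \subset \ell^\infty(\Gamma)$ consist of the functions $F$ such that $F(g_n) \to 0$ whenever $(\iota(u_{g_n}))$ escapes. It is an ideal, invariant under left and right translation.

\begin{lemma}\label{L: coeff}
Let $T \in \X$, $h, k \in \Gamma$ and $a \in P$. Then

(1). $\tilde T_h(\,\cdot\, k) - \tilde T_h \in \mathcal I$, and

(2). $(\widetilde{Ta})_h - (\widetilde{aT})_h \in \mathcal I$.
\end{lemma}
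\begin{proof}
Suppose $y_n = \iota(u_{g_n})$ escapes. Then so does $x_n = \iota(u_{h^{-1}g_n})$.

For (1), set $z = \iota(u_k)$. Then
\[ \tilde T_h(g_nk) - \tilde T_h(g_n) = \langle (1 \otimes T)(x_nz), y_nz\rangle - \langle (1 \otimes T)x_n, y_n\rangle, \]
which tends to $0$ by \eqref{E: boundary} applied to $(x_n)$ and $(y_nz)$.

For (2), set $z = 1 \otimes a$. Since $z$ commutes with $\iota(M)$, we have
\[ (\widetilde{Ta})_h(g_n) = \langle (1 \otimes T)(x_nz), y_n\rangle \quad\text{and}\quad (\widetilde{aT})_h(g_n) = \langle (1 \otimes T)x_n, y_nz^*\rangle. \]
Now apply \eqref{E: boundary}.
\end{proof}

\subsection{A crossed product at infinity}\label{SS: crossed}
For the rest of this section, assume toward a contradiction that $\Delta(P) \nprec M \ten P$. Choose unitaries $v_n \in P$ as in Theorem \ref{T: twine}, and let $\mu_n$ be the probability measure $\mu_n(g) = |\tau(v_nu_g^*)|^2$ on $\Gamma$. For $b \in Q$,
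\[ \sum_g \mu_n(g)\|E_P(u_gb)\|_2^2 = \|E_{M \ten P}(\Delta(v_n)(1 \otimes b))\|_2^2 \to 0. \]
Take a $\|\cdot\|_2$-dense sequence $(b_i)$ in $(Q)_1$ and set $d(g) = \sum_i 2^{-i}\|E_P(u_gb_i)\|_2^2$. Then $\int d \, d\mu_n \to 0$, and $(\iota(u_{g_n}))$ escapes if and only if $d(g_n) \to 0$. Each $F \in \mathcal I$ is thus uniformly small where $d$ is small, and therefore
\begin{equation}\label{E: null}
\int |F|^2 \, d\mu_n \to 0 \qquad \text{for all } F \in \mathcal I.
\end{equation}

Fix a free ultrafilter $\omega$ on $\mathbb N$. The algebra $\B(\ell^2(\Gamma))$ acts on the Hilbert space ultrapower $\ell^2(\Gamma)^\omega$, which contains the unit vector $\eta = (v_n)_n$. Let $\cH$ be the closed span of the vectors $F\lambda_g\rho_h\eta$, for $F \in \ell^\infty(\Gamma)$ and $g, h \in \Gamma$. Write $\pi$ for the resulting representation of $C^*(\ell^\infty(\Gamma), \lambda, \rho)$ on $\cH$. By \eqref{E: null} and the translation invariance of $\mathcal I$, we have $\pi(\mathcal I) = 0$.

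Set
\[ \D = \pi(\ell^\infty(\Gamma))'' \quad\text{and}\quad \D_0 = \D \cap \pi(\rho(\Gamma))'. \]
The group $\Gamma$ acts on both by $\alpha_g = \Ad\,\pi(\lambda_g)$. Form the von Neumann algebra crossed products
\[ M \subset \cM = \D_0 \rtimes \Gamma \subset \D \rtimes \Gamma. \]
Recall that $\D \rtimes \Gamma$ consists of all bounded operators on $\cH \otimes \ell^2(\Gamma)$ with a matrix of the form $(\alpha_{s^{-1}}(x_{st^{-1}}))_{s,t \in \Gamma}$, where the Fourier coefficients $x_h$ lie in $\D$. The same description holds for $\D_0$.

\begin{lemma}\label{L: psi}
There is a unital completely positive $M$-bimodular map $\Psi: \B(\ell^2(\Gamma)) \to \D \rtimes \Gamma$ such that $\Psi(T)$ has Fourier coefficients $\pi(T_h)$. For $T \in \X$ and $a \in P$, we have $\Psi(\tilde T) \in \cM$ and $\Psi(\widetilde{Ta}) = \Psi(\widetilde{aT})$.
\end{lemma}
\begin{proof}
The proposed $(s,t)$ entry of $\Psi(T)$ is $\pi$ applied to the function $g \mapsto \langle Tu_{tg}, u_{sg}\rangle$. As $s$ and $t$ range over a finite set $E$, these functions form, at each $g$, the compression of $T$ to $\ell^2(Eg)$. So every finite corner of $\Psi$ is unital and completely positive. Hence $\Psi$ is well defined, unital and completely positive. For $x \in M$ the function $x_h$ is the constant $\tau(xu_h^*)$, so $\Psi(x) = x$. Thus $M$ lies in the multiplicative domain of $\Psi$. The last two claims follow from Lemma \ref{L: coeff} and $\pi(\mathcal I) = 0$.
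\end{proof}

The next proposition is the only place where weak amenability is used.

\begin{prop}\label{P: expectation}
There is a conditional expectation $\Phi: \cM \to Q$.
\end{prop}
\begin{proof}
Take $m_j$ and $\kappa$ as in Section \ref{SS: W}. Define $\Xi_j: \D \rtimes \Gamma \to \B(\cH)$ by the finite sum
\[ \Xi_j(x) = \sum_h m_j(h)\, x_h\, \pi(\lambda_h). \]
This map is normal, and we claim that $\|\Xi_j\|_{cb} \le \kappa$.

The reduced crossed product $\ell^\infty(\Gamma) \rtimes_r \Gamma$ is the $C^*$-algebra generated by $\ell^\infty(\Gamma)$ and $\lambda(\Gamma)$ on $\ell^2(\Gamma)$. On this algebra $\Psi$ is the $*$-homomorphism induced by $\pi|_{\ell^\infty(\Gamma)}$, and its range is weakly dense in $\D \rtimes \Gamma$. Moreover, on this algebra
\[ \Xi_j \circ \Psi = \pi \circ m_j, \]
and the right side has completely bounded norm at most $\kappa$. A $*$-homomorphism maps the open unit ball onto the open unit ball of its range, at every matrix level. The claim now follows from Kaplansky's density theorem and the normality of $\Xi_j$.

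Let $V: \ell^2(\Gamma) \to \cH$ be the isometry $Vu_g = (v_nu_g)_n$. It satisfies $V\rho_h = \pi(\rho_h)V$. If $x \in \cM$, then $\Xi_j(x)$ commutes with $\pi(\rho(\Gamma))$, because the coefficients of $x$ lie in $\D_0$. Hence
\[ V^*\Xi_j(x)V \in \rho(\Gamma)' = M \qquad \text{for } x \in \cM. \]
For $b \in Q$, the operator $V^*\Xi_j(b)V$ is the weak limit along $\omega$ of $v_n^*m_j(b)v_n$. Since $v_n$ commutes with $b$,
\[ \|V^*\Xi_j(b)V - b\|_2 \le \|m_j(b) - b\|_2 \to 0. \]
So any point-ultraweak cluster point of the maps $x \mapsto E_Q(V^*\Xi_j(x)V)$ is a completely bounded projection of $\cM$ onto $Q$. Theorem \ref{T: pisier} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T: comult}}
Under the assumption of Section \ref{SS: crossed}, define a state on the operator system $\X$ by
\[ \varphi(T) = \tau\big(\Phi(\Psi(\tilde T))\big). \]
For $x \in M$ we have $\varphi(x) = \tau(E_Q(x)) = \tau(x)$. The three maps $T \mapsto \tilde T$, $\Psi$ and $\Phi$ are $Q$-bimodular, so $\varphi(bT) = \varphi(Tb)$ for $b \in Q$. By Lemma \ref{L: psi}, $\varphi(aT) = \varphi(Ta)$ for $a \in P$. Since $\X$ is an $M$-bimodule, $\varphi(xT) = \varphi(Tx)$ for every $x$ in the algebraic tensor product of $P$ and $Q$.

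Extend $\varphi$ to a state on $\B(L^2(M))$. The Cauchy--Schwarz inequality bounds both $|\varphi(xT)|$ and $|\varphi(Tx)|$ by $\|T\|\|x\|_2$ for $x \in M$. Hence $\varphi(xT) = \varphi(Tx)$ for all $x \in M$ and $T \in \X$. In particular $\varphi(u_gFu_g^*) = \varphi(F)$ for $F \in \bS(\Gamma)$ and $g \in \Gamma$. This contradicts proper proximality.

Thus $\Delta(P) \prec M \ten P$. The normalizer of $\Delta(P)$ generates an algebra containing $\Delta(M)$, and $\Delta(M)' \cap (M \ten M) = \CC$ because $\Gamma$ is icc. So Lemma \ref{L: facts}(1) gives $\Delta(P) \prec^s M \ten P$. \qed

\section{Tensor Decompositions of $L(\Gamma)$}\label{S: group}

We use two results of Drimbe, Hoff and Ioana. The first is a form of Ioana's ultrapower technique \cite{Io12}.

\begin{theorem}[{\cite[Theorems 4.1 and 6.1]{DHI19}}]\label{T: DHI}
Let $\Gamma$ be a countable icc group and $M = L(\Gamma)$.

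(1). Let $P, N \subset M$ satisfy $\Delta(P) \prec M \ten N$. Then there is a decreasing sequence of subgroups $\Sigma_k < \Gamma$ such that $P \prec L(\Sigma_k)$ for every $k$ and $N' \cap M \prec L(\bigcup_k C_\Gamma(\Sigma_k))$.

(2). Let $M = P_1 \ten P_2$. Suppose there are subgroups $\Sigma_i < \Gamma$ with $P_i \prec^s L(\Sigma_i)$ and $L(\Sigma_i) \prec^s P_i$ for $i = 1, 2$. Then there are a decomposition $\Gamma = \Gamma_1 \times \Gamma_2$, a number $t > 0$ and a unitary $u$ with $P_1^t = uL(\Gamma_1)u^*$ and $P_2^{1/t} = uL(\Gamma_2)u^*$.
\end{theorem}

The next proposition connects the two parts. Its first step is a spectral gap argument in the spirit of \cite[Sections 4 and 5]{IM22}.

\begin{prop}\label{P: subgroup}
Let $\Gamma$ be icc and suppose $M = L(\Gamma) = P \ten Q$ does not have property Gamma. If $\Delta(P) \prec^s M \ten P$, then there is a subgroup $\Sigma < \Gamma$ with $P \prec^s L(\Sigma)$ and $L(\Sigma) \prec^s P$.
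\end{prop}
\begin{proof}
Take $\Sigma_k$ from Theorem \ref{T: DHI}(1) with $N = P$. Since $P$ is regular in the factor $M$, we have $P \prec^s L(\Sigma_k)$ for all $k$. The algebras $N_k = L(\Sigma_k)' \cap M$ increase. The algebra $N_\infty$ they generate contains $L(\bigcup_k C_\Gamma(\Sigma_k))$, so $Q \prec N_\infty$.

\emph{Step 1: $L(\Sigma_k) \prec P$ for some $k$.}
The factor $Q$ does not have property Gamma. By \cite[Theorem 2.1]{Co76}, there are $b_1, \dots, b_r \in \U(Q)$ such that $0$ is isolated in the spectrum of
\[ H = \sum_{i} |b_i - Jb_i^*J|^2 \in \B(L^2(M)), \]
and $\ker H = L^2(P)$. Thus $e_P$ is a continuous function of $H$ and belongs to $\mathcal A = C^*(M, JMJ)$.

For each $k$, let $(\nu_{k,j})_j$ be the Ces\`aro averages of the convolution powers of a fully supported symmetric probability measure on $\Sigma_k$. By the mean ergodic theorem for the conjugation action on $L^2(M)$, the limit
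\[ \omega_k(T) = \lim_j \sum_{g} \nu_{k,j}(g)\langle Tu_g, u_g\rangle, \qquad T \in \mathcal A, \]
exists, and $\omega_k(xJy^*J) = \tau(E_{N_k}(x)y)$ for $x, y \in M$. So the states $\omega_k$ converge pointwise on $\mathcal A$ to a state $\omega_\infty$ with $\omega_\infty(xJy^*J) = \tau(E_{N_\infty}(x)y)$.

The GNS representation of $\omega_\infty$ is the $M$-$M$ bimodule $L^2(\langle M, e_{N_\infty}\rangle)$. Since $Q \prec N_\infty$, it has a nonzero $Q$-central vector. Such a vector is killed by $H$, so $e_P$ is nonzero in this representation. Hence there is a finite sum $T = \sum_i x_iJy_i^*J$ with $\omega_\infty(T^*e_PT) > 0$. Fix $k$ with $\omega_k(T^*e_PT) > 0$.

Suppose $L(\Sigma_k) \nprec P$. Then the conjugation representation of $\Sigma_k$ on $L^2(\langle M, e_P\rangle)$ has no nonzero invariant vector. For $x, y \in M$, the function
\[ g \mapsto \|E_P(xu_gy)\|_2^2 = \Tr(x^*e_Px \, u_g \, ye_Py^* \, u_g^*) \]
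is a coefficient of this representation, so its $\nu_{k,j}$-averages tend to $0$. This gives $\omega_k(T^*e_PT) = 0$, a contradiction. Set $\Sigma = \Sigma_k$.

\emph{Step 2: $L(\Sigma) \prec^s P$.}
By Lemma \ref{L: facts}(1), there is a nonzero projection $z \in L(\Sigma)' \cap M$ such that $S = \{u_gz : g \in \Sigma\}$ is tight over $P$.

We claim that $\Delta(S)$ is tight over $M \ten P$. Choose an orthonormal basis $(c_i)$ of $L^2(Q)$ contained in $Q$. The elements $x \in S$ are uniformly $\|\cdot\|_2$-approximated by the sums $\sum_{i \le n} E_P(xc_i^*)c_i$. Apply $\Delta$ to these sums. The claim follows, since $\Delta((P)_1)$ is tight over $M \ten P$ and the $\Delta(c_i)$ are fixed.

Let $f$ be a finite rank projection on $L^2(Q)$ and write $f^\perp = 1 \otimes (1-f)$ on $L^2(M)$. For $g \in \Sigma$,
\[ \|(1 \otimes f^\perp)\Delta(u_gz)\|_2^2 = \sum_{h} |\tau(u_gzu_h^*)|^2\,\|f^\perp u_h\|_2^2 \ge \tau(z)^2\|f^\perp u_g\|_2^2. \]
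So $\{u_g : g \in \Sigma\}$ is tight over $P$. For any nonzero projection $z' \in L(\Sigma)' \cap M$, the group $\{u_gz' : g \in \Sigma\}$ is then tight over $P$ as well. Its elements all have $\|\cdot\|_2$-norm $\|z'\|_2 > 0$, so it satisfies Theorem \ref{T: twine}(1). Thus $L(\Sigma)z' \prec P$.
\end{proof}

\subsection{Proof of Theorem \ref{T: group}}
The factor $L(\Gamma)$ does not have property Gamma. Apply Theorem \ref{T: comult} and Proposition \ref{P: subgroup} to $P$, and then to $Q$. The conclusion follows from Theorem \ref{T: DHI}(2). For the last sentence of the theorem, note that a nontrivial direct factor of an icc group is infinite and icc. \qed

\subsection{Proof of Corollary \ref{C: product}}
The group $\Gamma = \Gamma_1 \times \cdots \times \Gamma_k$ is in $\W$.

For (1), $\Lambda$ is icc and belongs to $\W$, since $L(\Lambda) \cong L(\Gamma)$. Theorem \ref{T: group} splits off a direct factor $\Lambda_1$ corresponding to $L(\Gamma_1)$. Its complement is again in $\W$, and its von Neumann algebra is an amplification of $L(\Gamma_2) \ten \cdots \ten L(\Gamma_k)$. We continue by induction.

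For (2), each $L(\Gamma_i)$ is prime by Theorem \ref{T: group}. Suppose $\Gamma = \Lambda \times \Lambda'$, and write $g \in \Gamma_i$ as $g = hh'$ with $h \in \Lambda$ and $h' \in \Lambda'$. Both $h$ and $h'$ commute with everything that $g$ commutes with, and in particular with $\prod_{j \ne i}\Gamma_j$. As $\Gamma$ has trivial center, $h, h' \in \Gamma_i$. So $\Gamma_i = (\Gamma_i \cap \Lambda) \times (\Gamma_i \cap \Lambda')$, and $\Gamma_i$ lies in $\Lambda$ or in $\Lambda'$. Every direct factor of $\Gamma$ is therefore a product of some of the $\Gamma_i$. By Theorem \ref{T: group}, $P_1$ is stably unitarily conjugate to the von Neumann algebra of such a product. This product has a single term because $P_1$ is prime. Pass to relative commutants and induct. \qed

\section{Splitting the Cartan Subalgebra}\label{S: cartan}

\subsection{A criterion for splitting}
In this subsection $M = P \ten Q$ is a tensor product of ${\rm II}_1$ factors and $A \subset M$ is a Cartan subalgebra. Call a unital subalgebra $C \subset A$ \emph{one-sided} if $Cp \prec P$ for every nonzero projection $p \in A$, or if the same holds with $Q$ in place of $P$. Arguments related to the next lemma appear in \cite{Dr20}.

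\begin{lemma}\label{L: joint}
Let $D \subset A$ be generated by finitely many one-sided subalgebras. Then there are abelian subalgebras $B_P \subset P$ and $B_Q \subset Q$ and a nonzero partial isometry $v \in M$ with the following properties: $v^*v \in A$, the projection $e = vv^*$ commutes with $B = B_P \ten B_Q$, and $vDv^* = Be$.
\end{lemma}
\begin{proof}
We induct on the number of generating subalgebras, starting from $D = B = \CC$ and $v = 1$. Suppose $B$ and $v$ work for $D$, and let $C \subset A$ be one-sided, say on the side of $P$.

Set $N = B' \cap M = P_0 \ten Q_0$, where $P_0 = B_P' \cap P$ and $Q_0 = B_Q' \cap Q$. Then $vAv^*$ is a maximal abelian subalgebra of $eNe$. Its subalgebra $C_1 = vCv^*$ satisfies $C_1 \prec_M P$, so $C_1 \prec_N P_0$ by Lemma \ref{L: local}. Take a projection $p \in C_1$, a $*$-homomorphism $\theta: C_1p \to P_0$ and a nonzero partial isometry $w \in Np$ as in Theorem \ref{T: twine}(3).

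The projection $w^*w$ lies in $C_1' \cap eNe$, an algebra in which $vAv^*$ is maximal abelian. Multiplying $w$ on the right by a partial isometry of that algebra, we may assume $w^*w \in vAv^*$.

Now $v' = wv$ is a nonzero partial isometry with $v'^*v' \in A$, so $x \mapsto v'xv'^*$ is a $*$-homomorphism on $A$. The projection $e' = ww^*$ commutes with $B$ and with $\theta(C_1p)$. We have $v'Dv'^* = Be'$ because $w$ commutes with $B$, and $v'Cv'^* = \theta(C_1p)e'$. The algebra $B_P'$ generated by $B_P$ and $\theta(C_1p)$ is abelian, since $P_0$ commutes with $B_P$. So this algebra, $B_Q$ and $v'$ work for $D \vee C$.
\end{proof}

\begin{prop}\label{P: split}
If $A$ is generated by finitely many one-sided subalgebras, then $A$ is unitarily conjugate to $A_P \ten A_Q$ for some Cartan subalgebras $A_P \subset P$ and $A_Q \subset Q$.
\end{prop}
\begin{proof}
Apply Lemma \ref{L: joint} with $D = A$. Choose maximal abelian subalgebras $C_P = L^\infty(Y_1)$ of $P$ and $C_Q = L^\infty(Y_2)$ of $Q$ containing $B_P$ and $B_Q$. Then $C = C_P \ten C_Q$ is maximal abelian in $B' \cap M$. After multiplying $v$ on the left by a partial isometry of $B' \cap M$, we may assume $e \in C$. Since $Be = vAv^*$ is maximal abelian in $eMe$, we get $Ce = vAv^*$. So $Ce$ is Cartan in $eMe$, and hence in the intermediate algebra $e(P \ten C_Q)e$.

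View $e$ as a subset of $Y_1 \times Y_2$, with slices $e_{y_2} \subset Y_1$ and $e^{y_1} \subset Y_2$. Disintegrating over $C_Q$, we see that $C_Pe_{y_2}$ is Cartan in $e_{y_2}Pe_{y_2}$ for a.e.\ $y_2$ with $e_{y_2} \ne 0$. The symmetric statement holds for $Q$. By Fubini's theorem,
\[ \iint \tau\big(e(e_{y_2} \otimes e^{y_1})\big)\,dy_1\,dy_2 = \int_e \tau(e^{y_1})\,\tau(e_{y_2})\,dy_1\,dy_2 > 0. \]
So we can fix $y_1$ and $y_2$ for which both Cartan statements hold and $e(e_{y_2} \otimes e^{y_1}) \ne 0$.

Extend $C_Pe_{y_2}$ and $C_Qe^{y_1}$ to Cartan subalgebras $A_P \subset P$ and $A_Q \subset Q$. The Cartan subalgebra $A_P \ten A_Q$ of $M$ shares a nonzero corner with $vAv^*$. It is therefore unitarily conjugate to $A$.
\end{proof}

\subsection{From Cartan rigidity to classical decompositions}

\begin{theorem}\label{T: flip}
Let $\R$ be an ergodic countable pmp equivalence relation on a nonatomic space $X$. Set $M = L(\R)$ and $A = L^\infty(X)$. Suppose that every automorphism of $M \ten M$ maps $A \ten A$ onto a unitary conjugate of itself. Then every decomposition of $M$ as a tensor product of two ${\rm II}_1$ factors is classical.
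\end{theorem}
\begin{proof}
Let $M = P \ten Q$. Following \cite{IM22}, let $\sigma$ be the automorphism of $M \ten M$ that exchanges the two copies of $P$ and fixes both copies of $Q$. Choose a unitary $w$ such that $\theta = \Ad(w) \circ \sigma$ preserves $A \ten A$. The algebras $D_1 = \theta(A \otimes 1)$ and $D_2 = \theta(1 \otimes A)$ generate $A \ten A$, and
\[ D_1 \subset w(Q \ten M)w^*, \qquad D_2 \subset w(P \ten M)w^*. \]

Regard elements of $A \ten A$ as measurable fields $y \mapsto d(y) \in A$ over the second copy of $X$. Fix a countable generating set of each $D_i$, and let $D_i^y \subset A$ be the unital von Neumann algebra generated by its values at $y$. For a.e.\ $y$ we have $D_1^y \vee D_2^y = A$. We show that for a.e.\ $y$ both algebras are one-sided.

Identify $\langle M, e_Q\rangle$ with $\B(L^2(P)) \ten Q$, and let $f_n \uparrow 1$ be finite rank projections on $L^2(P)$. Each $f_n$ commutes with $Q \ten M$. So $w(f_n \otimes 1)w^* \in \langle M, e_Q\rangle \ten M$ is a projection of finite trace commuting with $D_1$. Set
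\[ g_n = (\id \otimes E_A)\big(w(f_n \otimes 1)w^*\big) \in \langle M, e_Q\rangle \ten A. \]
Since $D_1 \subset M \ten A$, the element $g_n$ still commutes with $D_1$. It has finite trace, and $g_n \uparrow 1$. Thus for a.e.\ $y$, the positive operators $g_n(y) \in \langle M, e_Q\rangle$ have finite trace, commute with $D_1^y$, and increase to $1$.

Fix such a $y$ and a nonzero projection $p \in A$. For large $n$, the operator $pg_n(y)p$ is nonzero, has finite trace, and commutes with $D_1^yp$. So $D_1^yp \prec Q$ by Theorem \ref{T: twine}(2). Exchanging the roles of $P$ and $Q$ gives $D_2^yp \prec P$. Proposition \ref{P: split} and Lemma \ref{L: classical} now finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T: action}}
Boutonnet, Ioana and Peterson proved the following for a free ergodic pmp action $\Lambda \on Y$ of a properly proximal group \cite[Theorems 1.1 and 1.5]{BIP21}. Every weakly compact Cartan subalgebra of $L^\infty(Y) \rtimes \Lambda$ is unitarily conjugate to $L^\infty(Y)$. If $\Lambda$ is weakly amenable, then every Cartan subalgebra is.

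Apply this to $\Gamma \times \Gamma \on X \times X$. If $\Gamma \in \W$, then $\Gamma \times \Gamma \in \W$, and the hypothesis of Theorem \ref{T: flip} holds. If instead the action is compact, then $A \ten A$ is a weakly compact Cartan subalgebra \cite{OP10}. So is its image under any automorphism, and the hypothesis holds again. \qed

\section{Unique Prime Factorization in the Presence of Property Gamma}\label{S: gamma}

Let $\R_1, \dots, \R_k$ be as in Theorem \ref{T: gamma}, on spaces $X_1, \dots, X_k$. Write $A_i = L^\infty(X_i)$, $A_I = \overline{\bigotimes}_{i \in I}A_i$ and $\hat M_i = M_{\{i\}^c}$. Fix a decomposition $M = L(\R) = P \ten Q$ into ${\rm II}_1$ factors, and let $A$ be the canonical Cartan subalgebra.

\subsection{Hoff's deformation}
For each $i$, Hoff constructs an s-malleable deformation of $L(\R_i)$ \cite[Sections 4 and 5]{Ho16}. Extending it by the identity on $\hat M_i$ gives a deformation $(\alpha_t)$ of $M$ inside a tracial algebra $\tilde M$. It has the following properties \cite[Lemma 3.1 and the proof of Theorem 6.4]{Ho16}.
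\begin{itemize}
\item The convergence $\alpha_t \to \id$ is not uniform in $\|\cdot\|_2$ on $(M)_1$.
\item The bimodule $L^2(\tilde M) \ominus L^2(M)$ is weakly contained in $L^2(M) \otimes_{\hat M_i} L^2(M)$ and is mixing relative to $A_i \ten \hat M_i$.
\item With $\delta_t = (\id - E_M) \circ \alpha_t$, for commuting $x, y \in (M)_1$,
\begin{equation}\label{E: trans}
\|\alpha_{2t}(x) - x\|_2 \le 2\|\delta_t(x)\|_2, \qquad \|[\delta_t(x), y]\|_2 \le 2\|\alpha_t(y) - y\|_2.
\end{equation}
\end{itemize}
The next lemma isolates the part of Hoff's argument that does not use strong ergodicity.

\begin{lemma}\label{L: dichotomy}
If $A_i \nprec Q$, then $Q$ is amenable relative to $\hat M_i$. The same holds for $P$.
\end{lemma}
\begin{proof}
Suppose first that $\alpha_t \to \id$ uniformly on $(P)_1$. By Lemma \ref{L: facts}(2), $A_i \nprec Q$ implies $P \nprec A_i \ten \hat M_i$. Choose unitaries $w_n \in P$ witnessing this. For $y \in (Q)_1$, relative mixing gives $\langle w_n\delta_t(y), \delta_t(y)w_n\rangle \to 0$. So by \eqref{E: trans},
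\[ \sqrt 2\,\|\delta_t(y)\|_2 = \lim_n \|[\delta_t(y), w_n]\|_2 \le 2\sup_{x \in (P)_1}\|\alpha_t(x) - x\|_2. \]
The convergence is then uniform on $(Q)_1$, and hence on the group $\mathcal G = \U(P)\U(Q)$. Let $a_t$ be the element of minimal $\|\cdot\|_2$-norm in the closed convex hull of $\{\alpha_t(w)w^* : w \in \mathcal G\}$. Then $\|a_t - 1\|_2 \to 0$, and $\alpha_t(x)a_t = a_tx$ for all $x \in M$. This makes the convergence uniform on $(M)_1$, which is false.

So the convergence is not uniform on $(P)_1$. By \eqref{E: trans}, there are $t_n \to 0$ and $x_n \in (P)_1$ such that the vectors $\xi_n = \delta_{t_n}(x_n)$ are bounded away from $0$ and asymptotically commute with $Q$. They also satisfy $\|x\xi_n\|_2 \le \|x\|_2$ for $x \in M$. As $Q' \cap M$ is a factor, \cite[Lemma 2.3]{Ho16} shows that ${}_ML^2(M)_Q$ is weakly contained in $L^2(\tilde M) \ominus L^2(M)$. It is therefore weakly contained in $L^2(M) \otimes_{\hat M_i} L^2(M)$, which means that $Q$ is amenable relative to $\hat M_i$.
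\end{proof}

\begin{prop}\label{P: sides}
For every $i$, either $A_i \prec P$ or $A_i \prec Q$.
\end{prop}
\begin{proof}
Let $K$ be the set of indices for which both fail, and suppose $K \ne \emptyset$. By Lemma \ref{L: dichotomy} and Lemma \ref{L: facts}(4), both $P$ and $Q$ are amenable relative to $\bigcap_{i \in K}\hat M_i = M_{K^c}$.

Each $A_i$ is regular in $M$, so for $i \notin K$ it is one-sided by Lemma \ref{L: facts}(1). Apply Lemma \ref{L: joint} to $D = A_{K^c}$, and write $N = B' \cap M = P_0 \ten Q_0$ as before. Taking relative commutants in $vDv^* = Be$ gives
\begin{equation}\label{E: corner}
eNe = v(D \ten M_K)v^*.
\end{equation}
Let $z$ be the central support of $e$ in $N$. By \eqref{E: corner} we have $Nz \prec^s D \ten M_K$, so $P_0z$ is amenable relative to $D \ten M_K$. It is also amenable relative to $M_{K^c}$, because $P$ is. By Lemma \ref{L: facts}(4), $P_0z$ is amenable relative to the abelian algebra $D$, and hence amenable. The same is true of $Q_0z$.

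These two algebras commute and generate $Nz$, so $Nz$ is amenable. By \eqref{E: corner}, $D \ten M_K$ has a nonzero amenable corner. This contradicts the nonamenability of the factor $M_K$.
\end{proof}

\subsection{Proof of Theorem \ref{T: gamma}}
We prove (1). Let $I = \{i : A_i \prec P\}$, so that $A_i \prec Q$ for $i \notin I$. Every $A_i$ is one-sided, so the decomposition is classical by Proposition \ref{P: split} and Lemma \ref{L: classical}. Inner automorphisms and the maps $\psi_c$ do not affect the relations $A_i \prec P$ and $A_i \prec Q$. We may therefore assume that $\R = \cS_1 \times \cS_2$ on $Y_1 \times Y_2$, with $P = L(\cS_1)$ and $Q = L(\cS_2)$.

Write $x_i(y_1, y_2)$ for the $X_i$-coordinate of $(y_1, y_2)$. For $i \in I$, Lemma \ref{L: local} gives $A_i \prec_A L^\infty(Y_1)$. This means that $x_i$ is a function of $y_1$ on a set of positive measure. Consequently the set
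\[ \{(y_1, y_2, y_2') : (x_i(y_1, y_2), x_i(y_1, y_2')) \in \R_i\} \]
has positive measure. It is invariant under the ergodic relation $\cS_1 \times \cS_2 \times \cS_2$, so it is conull. The symmetric statement holds for $i \notin I$.

Fix a generic point $(y_1^0, y_2^0)$ and define
\[ \theta_1(y_1) = (x_i(y_1, y_2^0))_{i \in I}, \qquad \theta_2(y_2) = (x_i(y_1^0, y_2))_{i \notin I}. \]
Then $\theta(y_1, y_2) = (\theta_1(y_1), \theta_2(y_2))$ is $\R$-equivalent to $(y_1, y_2)$ almost everywhere. It follows that, on a conull set, two points of $Y_1$ are $\cS_1$-equivalent exactly when their images under $\theta_1$ are equivalent for $\prod_{i \in I}\R_i$. The same holds for $\theta_2$ and $I^c$. In particular each $\theta_j$ is countable-to-one, and both $I$ and $I^c$ are nonempty.

Choose sets $E_j \subset Y_j$ of positive measure on which $\theta_j$ is injective, and let $F_j = \theta_j(E_j)$. The restriction of $\theta$ to $E_1 \times E_2$ is injective with graph in $\R$, so it defines a partial isometry $v \in M$. As $\theta$ is a product map,
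\[ v\,(1_{E_1}P1_{E_1} \otimes 1_{E_2})\,v^* = 1_{F_1}M_I1_{F_1} \otimes 1_{F_2}. \]
Thus $P \prec M_I$ and $M_I \prec P$. Tensor factors that intertwine into each other are stably unitarily conjugate (\cite[Proposition 12]{OP04} and \cite[Section 3]{IM22}). So $P^t = uM_Iu^*$ for some $t > 0$ and some unitary $u$, and taking relative commutants gives $Q^{1/t} = uM_{I^c}u^*$. Undoing the automorphism applied at the start proves (1).

For (2) we induct on $m$. If $m = 1$, then $M$ is prime and $k = 1$. Otherwise, apply (1) with $P = P_1$. Since $P_1$ is prime, $I$ is a singleton. Then $M_{I^c}$ is isomorphic to an amplification of $P_2 \ten \cdots \ten P_m$, and the inductive hypothesis applies. \qed

\begin{thebibliography}{DKEP23}

\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

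\bibitem[CdSS16]{CdSS16} I. Chifan, R. de Santiago and T. Sinclair, \emph{W$^*$-rigidity for the von Neumann algebras of products of hyperbolic groups}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[CS95]{CS95} E. Christensen and A. M. Sinclair, \emph{Module mappings into von Neumann algebras and injectivity}, Proc. London Math. Soc. \textbf{71} (1995).

\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).

\bibitem[CH89]{CH89} M. Cowling and U. Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989).

\bibitem[DKEP23]{DKEP23} C. Ding, S. Kunnawalkam Elayavalli and J. Peterson, \emph{Properly proximal von Neumann algebras}, Duke Math. J. \textbf{172} (2023).

\bibitem[Dr20]{Dr20} D. Drimbe, \emph{Prime ${\rm II}_1$ factors arising from actions of product groups}, J. Funct. Anal. \textbf{278} (2020).

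\bibitem[DHI19]{DHI19} D. Drimbe, D. Hoff and A. Ioana, \emph{Prime ${\rm II}_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. \textbf{757} (2019).

\bibitem[Dy63]{Dy63} H. A. Dye, \emph{On groups of measure preserving transformations II}, Amer. J. Math. \textbf{85} (1963).

\bibitem[Ef75]{Ef75} E. G. Effros, \emph{Property $\Gamma$ and inner amenability}, Proc. Amer. Math. Soc. \textbf{47} (1975).

\bibitem[FM77]{FM77} J. Feldman and C. C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras I, II}, Trans. Amer. Math. Soc. \textbf{234} (1977).

\bibitem[Ge98]{Ge98} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras II}, Ann. of Math. \textbf{147} (1998).

\bibitem[GH10]{GH10} E. Guentner and N. Higson, \emph{Weak amenability of CAT(0)-cubical groups}, Geom. Dedicata \textbf{148} (2010).

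\bibitem[Ho16]{Ho16} D. J. Hoff, \emph{Von Neumann algebras of equivalence relations with nontrivial one-cohomology}, J. Funct. Anal. \textbf{270} (2016); arXiv:1506.00588.

\bibitem[HHL23]{HHL23} C. Horbez, J. Huang and J. L\'ecureux, \emph{Proper proximality in non-positive curvature}, Amer. J. Math. \textbf{145} (2023).

\bibitem[Io12]{Io12} A. Ioana, \emph{Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[IPV13]{IPV13} A. Ioana, S. Popa and S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. \textbf{178} (2013).

\bibitem[IPR24]{IPR24} I. Ishan, J. Peterson and L. Ruth, \emph{Von Neumann equivalence and properly proximal groups}, Adv. Math. \textbf{438} (2024).

\bibitem[IM22]{IM22} Y. Isono and A. Marrakchi, \emph{Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

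\bibitem[Ka84]{Ka84} R. V. Kadison, \emph{Diagonalizing matrices}, Amer. J. Math. \textbf{106} (1984).

\bibitem[Oz04]{Oz04} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004).

\bibitem[Oz08]{Oz08} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. \textbf{2} (2008).

\bibitem[Oz12]{Oz12} N. Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. \textbf{52} (2012).

\bibitem[OP04]{OP04} N. Ozawa and S. Popa, \emph{Some prime factorization results for type ${\rm II}_1$ factors}, Invent. Math. \textbf{156} (2004).

\bibitem[OP10]{OP10} N. Ozawa and S. Popa, \emph{On a class of ${\rm II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010).

\bibitem[Pe09]{Pe09} J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. \textbf{175} (2009).

\bibitem[Pi95]{Pi95} G. Pisier, \emph{Projections from a von Neumann algebra onto a subalgebra}, Bull. Soc. Math. France \textbf{123} (1995).

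\bibitem[Po06a]{Po06a} S. Popa, \emph{On a class of type ${\rm II}_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006).

\bibitem[Po06b]{Po06b} S. Popa, \emph{Strong rigidity of ${\rm II}_1$ factors arising from malleable actions of $w$-rigid groups I}, Invent. Math. \textbf{165} (2006).

\bibitem[PV14]{PV14} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for ${\rm II}_1$ factors arising from arbitrary actions of free groups}, Acta Math. \textbf{212} (2014).

\bibitem[Va08]{Va08} S. Vaes, \emph{Explicit computations of all finite index bimodules for a family of ${\rm II}_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem[Va13]{Va13} S. Vaes, \emph{One-cohomology and the uniqueness of the group measure space decomposition of a ${\rm II}_1$ factor}, Math. Ann. \textbf{355} (2013).

\end{thebibliography}

\end{document}
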